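# The structures between $\mathbb R_{\rm an}$ and $\mathbb R_{\rm an,exp}$: proof of a conjecture of van den Dries and Miller

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the 1996 conjecture of van den Dries and Miller that $\mathbb R_{\rm an}^{\mathbb R}$ is a maximal polynomially bounded reduct of $\mathbb R_{\rm an,exp}$. More generally, we classify the structures between $\mathcal S$ and $(\mathcal S,\exp)$ for every polynomially bounded o-minimal $\mathcal S$ that defines the restricted exponential. We also prove that adding the restricted exponential and sine, or real power functions, to any polynomially bounded o-minimal structure preserves polynomial boundedness.

## 1. Introduction

A *structure* is an o-minimal expansion of the real field, and definability allows real parameters. We write $\mathcal S\le\mathcal R$ if $\mathcal R$ defines every $\mathcal S$-definable set, and we identify structures with the same definable sets. The *field of exponents* $k(\mathcal S)$ is the set of $r\in\mathbb R$ such that $\mathcal S$ defines $x^r$ on $(0,\infty)$. For $\Lambda\subseteq\mathbb R$ put
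$$\mathcal S^\Lambda=(\mathcal S,(x^r)_{r\in\Lambda}),\qquad \mathcal S^{\rm re}=(\mathcal S,\exp|_{[0,1]}),\qquad \mathcal S^{\rm RE}=(\mathcal S^{\rm re},\sin|_{[0,\pi]}).$$

Van den Dries and Miller [DM, 2.5(6)] conjectured that no structure lies strictly between $\mathbb R_{\rm an}^{\mathbb R}$ and $\mathbb R_{\rm an,exp}$.

### Previous results

- Soufflet [So] and F.-V. and S. Kuhlmann [KK] proved the conjecture for subsets of $\mathbb R^2$. The result of [KK] covers every polynomially bounded $\mathcal S=\mathcal S^{\rm re}$, and germs at $+\infty$ in every model.
- Randriambololona [R] showed that, over nonarchimedean fields, germs at $+\infty$ need not determine the definable unary functions. He also showed that $\mathbb R_{\rm an,exp}$ has infinitely many maximal polynomially bounded reducts.
- Jones and Le Gal [JL] classified the structures between $\mathcal S$ and $\mathcal S^{\mathbb R}$ when $\mathcal S$ defines the restricted power functions. They deduced Theorem A below for subsets of $\mathbb R^2$.
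- Miller [M2, M3] proved that $\mathcal S^{\mathbb R}$ is polynomially bounded if $\mathcal S$ is polynomially bounded and defines the restricted power functions.

The conjecture is recorded as open in [JL]. So is the question whether Miller's last hypothesis can be dropped. We settle both.

### New results

**Theorem A.** *Let $\mathcal S$ be polynomially bounded and define $\exp|_{[0,1]}$. If $\mathcal S\le\mathcal R\le(\mathcal S,\exp)$, then $\mathcal R=(\mathcal S,\exp)$ or $\mathcal R=\mathcal S^{k(\mathcal R)}$.*

In particular, the structures between $\mathbb R_{\rm an}$ and $\mathbb R_{\rm an,exp}$ are exactly $\mathbb R_{\rm an,exp}$ and the $\mathbb R_{\rm an}^K$, for $K$ a subfield of $\mathbb R$. This proves the conjecture.

**Theorem B.** *If $\mathcal S$ is any polynomially bounded structure, then $\mathcal S^{\rm re}$ and $\mathcal S^{\rm RE}$ are polynomially bounded, with field of exponents $k(\mathcal S)$.*

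**Corollary C.** *Let $\mathcal S$ be any polynomially bounded structure.*

1. *For every $\Lambda\subseteq\mathbb R$, the structure $\mathcal S^\Lambda$ is polynomially bounded, with field of exponents $k(\mathcal S)(\Lambda)$.*
2. *$(\mathcal S^{\rm re})^{\mathbb R}$ is the greatest polynomially bounded structure between $\mathcal S$ and $(\mathcal S,\exp)$. Thus $\mathbb R_{\exp}$, unlike $\mathbb R_{\rm an,exp}$, has a greatest polynomially bounded reduct.*
3. *A subset of $\mathbb R^n$ definable in both $\mathbb R_{\rm an}$ and $\mathbb R_{\exp}$ is definable in $(\mathbb R,+,\cdot,\exp|_{[0,1]})$.*

Part 3 was known for $n\le2$ [JL].

### Method

Kaiser and Opris [KO] observed that the Lion–Rolin preparation [LR] becomes *pure* on *simple* cells, those with fibres $(0,d_x)$. On such cells the iterated logarithms form an asymptotic scale. A function of a smaller class can then be recognised by the absence of unwanted monomials.

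A simple cell describes the cut $0^+$. We show that an independent logarithmic scale exists at every cut of a saturated model that has small cofinality on one side. The first cut at which a function stops being $\mathcal S$-definable is always of this kind, and Theorem A follows. The construction of the scale adapts the Hardy field constructions of [DMM, KK].

Theorem B uses a lifting lemma for convex valuations, together with Taylor truncation in the manner of Wilkie [W] and Gabrielov [G]. A related lifting of nonsingular points appears in [BG].

## 2. Preliminaries

Let $\mathcal S$ be polynomially bounded, let $K=k(\mathcal S)$, and let $\mathcal E\ge\mathcal S$ be a structure, specified in each section. Give $\mathcal E$ a symbol for each of its definable sets and functions. This language has cardinality $\mathfrak c=2^{\aleph_0}$, and we call a set *small* if its cardinality is at most $\mathfrak c$. Fix elementary extensions $\mathcal E\prec M\prec U$, where $M$ is $\mathfrak c^+$-saturated and $U$ is $|M|^+$-saturated.

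For $\mathcal R\le\mathcal E$ and $A\subseteq U$, let $\langle A\rangle_{\mathcal R}$ be the closure of $A$ under $\mathcal R$-definable functions. It contains $\mathbb R$ and is an elementary substructure of the $\mathcal R$-reduct of $U$. An *$\mathcal S$-field* is a set $P=\langle P\rangle_{\mathcal S}$. We write $P\langle A\rangle=\langle P\cup A\rangle_{\mathcal S}$. Rank, denoted $\operatorname{rk}$, and independence refer to this closure.

Let $v$ be the valuation on $U$ whose ring is the convex hull of $\mathbb R$. For an $\mathcal S$-field $P$, the group $vP=v(P^\times)$ is a $K$-vector space. We write $u\approx1$ if $v(u-1)>0$. The residue field is $\mathbb R$, so $v(z)\in vP$ implies $z=cu$ with $c\in P$ and $u\approx1$.

We use basic o-minimality [D2] and the following results.

**(F1)** [M1] A structure that is not polynomially bounded defines $\exp$.

**(F2)** (Wilkie inequality, [D1, §5].) If $P\subseteq Q$ are $\mathcal S$-fields and $\operatorname{rk}(Q/P)$ is finite, then $\dim_K(vQ/vP)\le\operatorname{rk}(Q/P)$.

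**(F3)** [DL] Let $O\supseteq\mathbb R$ be a convex subring of $U$ with maximal ideal $\mathfrak m$. Every $\mathcal S$-field contained in $O$ extends to an $\mathcal S$-field $Q\subseteq O$ with $O=Q+\mathfrak m$.

**(F4)** [DS, Theorem B] If $\mathcal S$ defines $\exp|_{[0,1]}$ and $\mathcal E=(\mathcal S,\exp)$, then every $\mathcal S$-field closed under $\exp$ and $\log$ is closed under all $\mathcal E$-definable functions.

**(F5)** [Sp] The expansion of any structure by $\exp$ and $\arctan$ is o-minimal.

**(F6)** ([M3]; [M2] for $\mathbb R_{\rm an}$.) If $\mathcal S$ defines $\exp|_{[0,1]}$, then $\mathcal S^\Lambda$ is polynomially bounded with field of exponents $K(\Lambda)$. We need this only for Corollary C.

By (F2), for every $\mathcal S$-field $P$ and every $y\ne0$,
$$v(y)\notin vP\quad\Longrightarrow\quad v(P\langle y\rangle)=vP\oplus K\,v(y).\tag{1}$$

## 3. Proof of Theorem A

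Put $\mathcal E=(\mathcal S,\exp)$. By (F1) we may assume that $\mathcal R$ is polynomially bounded. Since $\mathcal S^{k(\mathcal R)}\le\mathcal R$, we may replace $\mathcal S$ by $\mathcal S^{k(\mathcal R)}$. Thus $k(\mathcal S)=k(\mathcal R)=K$, and we must show that $\mathcal R=\mathcal S$.

### Simple cuts

Let $\overline M=M\cup\{\pm\infty\}$. An element $y\in U\setminus M$ splits $\overline M$ into two sides. A subset $A$ of one side *approaches* $y$ if, for each $c$ on that side, some $a\in A$ equals $c$ or lies between $c$ and $y$.

Call $y$ **simple** if some small subset of one side approaches $y$. The cut $0^+$ is an example, with $A=\{0\}$.

**Lemma 3.1.** *Let $y$ be simple and $z\in\langle M,y\rangle_{\mathcal E}\setminus M$. Then $v(z-\theta)\notin vM$ for some $\theta\in M$.*

*Proof.* Write $z=g(y)$ with $g$ definable over $M$. By the monotonicity theorem, $g$ is continuous and strictly monotone on an interval around $y$ with endpoints in $\overline M$. It induces a monotone bijection between two closed intervals of $\overline M$, carrying the cut of $y$ to that of $z$. Hence $z$ is simple.

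Suppose that $v(z-c)\in vM$ for all $c\in M$. For each $c$ choose $m_c\in M$ with $m_c/(z-c)\approx1$, and put $c^*=c+\frac32m_c$. Then $c$ and $c^*$ lie on opposite sides of $z$, and $|z-c^*|<|z-c|$.

In particular both sides meet $M$, so a small set $A\subseteq M$ approaches $z$ from one side. Let $e\in M$ lie on the other side. Some $a\in A$ satisfies $|z-a|\le|z-e^*|$, and then $|z-a^*|<|z-e|$. So $A^*=\{a^*:a\in A\}$ approaches $z$ from the other side.

By saturation, some element of $M$ lies strictly between $A$ and $A^*$. It lies on neither side of $z$, a contradiction. ∎

The next proposition plays the role of pure preparation.

**Proposition 3.2.** *Let $y$ be simple and $H=\langle M,y\rangle_{\mathcal E}$. Then $H=M\langle B\rangle$ for a set $B\subseteq H^{>0}$ such that the family $(v(b))_{b\in B}$ is $K$-linearly independent over $vM$.*

*Proof.* Call $B\subseteq H^{>0}$ a *scale* if $(v(b))_{b\in B}$ is $K$-linearly independent over $vM$ and $\log B\subseteq M\langle B\rangle$.

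Let $B$ be a scale. By (1), each positive element of $M\langle B\rangle$ has the form $c\,b_1^{\lambda_1}\cdots b_n^{\lambda_n}u$, with $c\in M^{>0}$, $b_i\in B$, $\lambda_i\in K$, and $u\approx1$ in $M\langle B\rangle$. Since $\mathcal S$ defines $\log|_{[1/2,2]}$, the field $M\langle B\rangle$ is closed under $\log$.

*Logarithms.* By Lemma 3.1, choose $\theta_j\in M$ recursively so that
$$y_0=y-\theta_0,\qquad y_{j+1}=\log|y_j|-\theta_{j+1}$$
satisfy $v(y_j)\notin vM$. This is possible because $y_j\notin M$ implies $\log|y_j|\notin M$.

We have $v(y_{j+1})<0$, since otherwise $v(y_j)=v(\exp\theta_{j+1})\in vM$. For $j\ge1$ the element $|y_j|$ is therefore infinite. As $v(y_{j+1})\ne v(\theta_{j+1})$, we get
$$v(y_j)<v(\log|y_j|)=\min\{v(y_{j+1}),v(\theta_{j+1})\}\le v(y_{j+1}).$$
Thus $v(y_1)<v(y_2)<\cdots<0$.

Suppose that a nontrivial $K$-linear combination $\sum\lambda_jv(y_j)$ lies in $vM$. Then $\prod|y_j|^{\lambda_j}=cu$ with $c\in M^{>0}$ and $u\approx1$. Taking logarithms gives
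$$\sum\lambda_jy_{j+1}=c'+\log u,\qquad c'\in M.$$
The left side has value $v(y_{i+1})<0$, where $i$ is least with $\lambda_i\ne0$. Since $v(\log u)>0$, we obtain $v(y_{i+1})=v(c')\in vM$, a contradiction. So $\{|y_j|:j\ge0\}$ is a scale.

*Exponentials.* By Zorn's lemma, extend this set to a maximal scale $B$, and put $P=M\langle B\rangle$. Let $a\in P$. Then $v(\exp a)\in vP$, since otherwise $B\cup\{\exp a\}$ would be a larger scale. Write $\exp a=bu$ with $b\in P^{>0}$ and $u\approx1$. The infinitesimal $\log u=a-\log b$ lies in $P$. Since $\mathcal S$ defines $\exp|_{[-1,1]}$, we get $u\in P$, and so $\exp a\in P$.

Thus $P$ contains $y$ and is closed under $\exp$ and $\log$. By (F4), $P=H$. ∎

**Corollary 3.3.** *If $y$ is simple, then $\langle M,y\rangle_{\mathcal R}=M\langle y\rangle$.*

*Proof.* Let $z\in\langle M,y\rangle_{\mathcal R}$ and $N=M\langle y,z\rangle$. Since $N\subseteq\langle M,y\rangle_{\mathcal R}$, the inequality (F2) applied to $\mathcal R$ gives $\dim_K(vN/vM)\le1$.

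By Proposition 3.2, $N\subseteq P=M\langle b_1,\dots,b_n\rangle$ for some distinct $b_i\in B$. Now (F2) applied to $\mathcal S$ gives
$$n\le\dim_K(vP/vM)\le\operatorname{rk}(P/N)+1\le n-\operatorname{rk}(N/M)+1.$$
So $\operatorname{rk}(N/M)\le1$, which means $z\in M\langle y\rangle$. ∎

### Only simple cuts matter

**Proposition 3.4.** *Every function $f:M\to M$ that is $\mathcal R$-definable over $M$ is $\mathcal S$-definable over $M$.*

*Proof.* Let $I$ consist of $-\infty$ and all $b\in M$ such that $f|_{(-\infty,b]}$ is $\mathcal S$-definable over $M$. This is a proper initial segment of $\overline M$. Choose $y\in U$ with $I<y<\overline M\setminus I$.

We claim that $y$ is simple. For each $\mathcal S$-definable $F:\mathbb R^{k+1}\to\mathbb R$, the set
$$I_F=\{b\in M:\ \exists c\in M^k\ \forall x\le b\ \ f(x)=F(c,x)\}$$
is a definable initial segment of $M$, so it has a supremum $s_F\in\overline M$. There are only $\mathfrak c$ such functions $F$, and $I=\{-\infty\}\cup\bigcup_FI_F$. If every $s_F$ lies in $I$, these elements approach $y$ from below. If some $s_F\notin I$, it is the least element of $\overline M\setminus I$, and $\{s_F\}$ approaches $y$ from above. This proves the claim.

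By Corollary 3.3, $f(y)=g(y)$ for some $g$ that is $\mathcal S$-definable over $M$. By o-minimality, $f=g$ on an interval $(a,b)$ with $a\in I$ and $b\in\overline M\setminus I$. Hence $f|_{(-\infty,b)}$ is $\mathcal S$-definable over $M$. If $b\in M$, adding the point $(b,f(b))$ to the graph shows $b\in I$, which is false. So $b=+\infty$. ∎

We finish with a standard reduction (cf. [D3, Lemma 4.7] and [JL]). We show by induction on $n$ that every $\mathcal R$-definable function on $\mathbb R^n$ is $\mathcal S$-definable. The case $n=0$ is trivial.

Let $f:\mathbb R^{n+1}\to\mathbb R$ be $\mathcal R$-definable. By Proposition 3.4, for each $a\in M^n$ we have $f(a,\cdot)=F(c,\cdot)$ for some $\mathcal S$-definable $F$ and some tuple $c$ in $M$. By saturation, finitely many functions $F_1,\dots,F_l$ suffice for all $a$. The same then holds over $\mathbb R$.

Definable choice gives an $\mathcal R$-definable partition $\mathbb R^n=X_1\cup\dots\cup X_l$ and $\mathcal R$-definable maps $c_i$ on $\mathbb R^n$ such that
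$$f(a,x)=F_i(c_i(a),x)\qquad(a\in X_i,\ x\in\mathbb R).$$
By induction, the $c_i$ and the characteristic functions of the $X_i$ are $\mathcal S$-definable. Hence so is $f$. This proves Theorem A. ∎

## 4. Proof of Theorem B

Now $\mathcal S$ is any polynomially bounded structure, and $\mathcal E=(\mathcal S,\exp,\arctan)$, which is o-minimal by (F5). Fix $t\in U$ with $t>M$.

Let $\mathcal L$ be $\{\log\}$ or $\{\log,\arctan\}$, and let $\mathcal S'=(\mathcal S,(\ell|_{[1,2]})_{\ell\in\mathcal L})$. By the addition formulas, $\mathcal S'$ is $\mathcal S^{\rm re}$ or $\mathcal S^{\rm RE}$ respectively.

Given $\ell_1,\dots,\ell_n\in\mathcal L$, put
$$D=[1,2]^n\times[0,2]^n,\qquad\Phi(x,u)=(u_i-\ell_i(x_i))_{i\le n},\qquad\Gamma=D\cap\Phi^{-1}(0).$$
We use the same letters for their interpretations in $U$, and write $\Phi_I$ for the components indexed by $I$. The derivatives of $\Phi$ are rational functions. Consequently, **if $\psi$ is an $\mathcal S$-definable $C^1$ map into $D$, then the Jacobian $d(\Phi\circ\psi)$ is $\mathcal S$-definable** over the same parameters.

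The expression
$$T_b^k(p)=\sum_{1\le|\alpha|\le k}\frac{\partial^\alpha\Phi(b)}{\alpha!}(p-b)^\alpha$$
is semialgebraic in $(b,p)$. There are real constants $C_k$ such that, for $b\in\Gamma$ and $p\in D$,
$$|\Phi(p)-T_b^k(p)|\le C_k|p-b|^{k+1},\qquad\|d\Phi(p)-dT_b^k(p)\|\le C_k|p-b|^k.\tag{2}$$

We also use the following form of the contraction principle.

**(N)** Let $G$ be a $C^1$ map from the closed ball $B(s,r)\subseteq\mathbb R^e$ to $\mathbb R^e$, and let $A$ be an invertible matrix. Suppose that $\|A^{-1}dG-\mathrm{Id}\|\le\frac12$ on the ball and $|A^{-1}G(s)|\le r/2$. Then $G$ has a nonsingular zero $s'$ with $|s'-s|\le2|A^{-1}G(s)|$.

For definable maps, (2), (N) and the constant rank theorem transfer to $U$.

### Growth of solutions

**Lemma 4.1.** *Let $P$ be an $\mathcal S$-field, and let $X\subseteq D$ be $\mathcal S$-definable over $P$ with $X\cap\Gamma\ne\emptyset$ in $U$. Then there are a $C^1$ map $\psi:U^e\to X$, $\mathcal S$-definable over $P$, and a tuple $s\in U^e$ independent over $P$, such that $\Phi\circ\psi$ is an immersion and $\psi(s)\in\Gamma$.*

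*Proof.* Choose $p\in X\cap\Gamma$ of least rank $e$ over $P$. It lies in an $e$-dimensional $C^1$ cell contained in $X$, $\mathcal S$-definable over $P$, on which $\Phi$ has constant rank $\rho$. Parametrise the cell by a $C^1$ diffeomorphism $\psi$ from $U^e$ that is $\mathcal S$-definable over $P$. Put $s=\psi^{-1}(p)$ and $G=\Phi\circ\psi$.

Suppose that $\rho<e$. The set
$$W=\{(\sigma,w)\in U^e\times U^e:\ \sigma-w\perp\ker dG(\sigma)\}$$
is $\mathcal S$-definable over $P$ and has dimension $e+\rho<2e$. So there is $w\in P^e$ whose fibre $W_w$ has dimension less than $e$.

The nonempty closed definable manifold $G^{-1}(0)$ has a point $\sigma$ nearest to $w$, and this point lies in $W_w$. Then $\psi(\sigma)\in X\cap\Gamma$ has rank less than $e$ over $P$, a contradiction. ∎

**Lemma 4.2 (lifting).** *Let $O\supseteq M$ be a convex subring of $U$ with maximal ideal $\mathfrak m$, and let $p\in\Gamma$. There is $b\in\Gamma$ with $b\equiv p\pmod{\mathfrak m}$ and $M\langle b\rangle\subseteq O$. If $t\in O$, we can arrange that $M\langle t,b\rangle\subseteq O$.*

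*Proof.* Put $P_0=M\langle t\rangle$ if $t\in O$, and $P_0=M$ otherwise. By (1), $P_0\subseteq O$. Take $Q\supseteq P_0$ as in (F3). Then $\mathfrak m$ consists of the elements smaller in absolute value than every positive element of $Q$.

Let $b'$ be the tuple in $Q$ congruent to $p$. Then $b'\in D$, and $\Phi(b')\equiv0$ because $\Phi$ is Lipschitz on $D$. Choose a basis $s=(s_1,\dots,s_e)$ of $P_0\langle b'\rangle$ over $M$, with $s_e=t$ if $t\in O$.

Write $b'=\chi(s)$, where $\chi:\Omega\to D$ is a $C^1$ map on an open set, $\mathcal S$-definable over $M$. Put $G=\Phi\circ\chi$. Since $s$ is independent over $M$, we can shrink $\Omega$, still over $M$, so that each minor of $dG$ vanishes everywhere or nowhere. Let $\rho$ be the rank of $dG$. Choose a nonvanishing $\rho\times\rho$ minor, with rows $I$ and columns $J$.

Apply (N) to $G_I$ as a function of the variables in $J$, taking for $A$ its Jacobian at $s$. Since $dG$ is $\mathcal S$-definable, $A$ has entries in $Q$, and the radius can be chosen in $Q^{>0}$. As $G(s)\equiv0$, we obtain $s'\in\Omega$ with
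$$G_I(s')=0,\qquad s'\equiv s,\qquad s'_j=s_j\quad(j\notin J).$$
If $\rho=0$, take $s'=s$.

Every function $h$ that is $\mathcal S$-definable over $M$ is continuous at $s$. For each tolerance in $Q^{>0}$, a radius witnessing continuity can be chosen in $Q^{>0}$. Hence $h(s')\equiv h(s)\in Q$. It follows that $M\langle s'\rangle\subseteq O$, and that $b=\chi(s')$ satisfies $b\equiv p$ and $\Phi(b)\equiv0$.

The rows $I$ span the row space of $dG$, so $G$ is locally constant on the manifold $G_I^{-1}(0)$. This manifold is $\mathcal E$-definable over $M$. Thus $G$ takes finitely many values on it, all in $M^n$. Since $M\cap\mathfrak m=\{0\}$, we conclude that $\Phi(b)=G(s')=0$.

Finally, let $t\in O$. If $J$ can be chosen with $e\notin J$, then $s'_e=t$ and we are done. Otherwise the last column of $dG$ is nowhere in the span of the others, so every vector in $\ker dG$ has last coordinate $0$. The last coordinate is then locally constant on the manifold $G^{-1}(0)$, which forces $s'_e\in M$. This contradicts $s'_e\equiv t>M$. ∎

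**Proposition 4.3.** *Let $P=M\langle t\rangle$, and let $X\subseteq U^m\times D$ be $\mathcal S$-definable over $P$. If $X$ meets $U^m\times\Gamma$, then the intersection contains a point $p$ with the following property. For every nonzero $z\in P\langle p\rangle$ there is $\lambda\in K$ such that*
$$t^{\lambda-\varepsilon}<|z|<t^{\lambda+\varepsilon}\qquad\text{for all real }\varepsilon>0.\tag{3}$$

*Proof.* By projecting to $D$ and using definable choice in $\mathcal S$, we may assume $m=0$. Take $\psi$ and $s\in U^e$ from Lemma 4.1, and put $p=\psi(s)$ and $F=P\langle s\rangle$.

By (F2), $vF/vM$ has finite dimension over $K$. Hence there is $\tau\in F$ with $\tau\ge t$ such that every element of $F$ is bounded by a power of $\tau$. Put
$$O=\{x\in U:\ |x|\le\tau^{1/\nu}\text{ for all integers }\nu\ge1\}.$$
This is a convex subring that contains $M$ but not $\tau$. Take $b$ from Lemma 4.2, with $P\langle b\rangle\subseteq O$ if $t\in O$. Then $|p-b|\le\tau^{-1/\nu}$ for some $\nu$.

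*Claim.* For each nonzero $z\in F$ there is $z'\in P\langle b\rangle$ with $|z'-z|\le|z|/2$.

We may assume $e>0$. Write $z=\zeta(s)$, with $\zeta$ $\mathcal S$-definable over $P$. Since $s$ is independent over $P$, the function $\zeta$ is continuous at $s$. Choose $e$ rows $I$ such that $A=d(\Phi_I\circ\psi)(s)$ is invertible. For all small enough $r>0$, the following hold on $B(s,r)$:
$$|\zeta-z|\le\tfrac12|z|,\qquad|\psi-p|\le\tau^{-1/\nu},\qquad\|d\psi\|\le\tfrac1r,\qquad\|A^{-1}d(\Phi_I\circ\psi)-\mathrm{Id}\|\le\tfrac14.$$
These conditions on $r$ are $\mathcal S$-definable over $F$, so we can take $r\in F$.

Put $G_k=(T_b^k)_I\circ\psi$. By (2),
$$|G_k(s)|\le C_k\tau^{-k/\nu},\qquad\|dG_k-d(\Phi_I\circ\psi)\|\le2^kC_k\tau^{-k/\nu}/r\quad\text{on }B(s,r).$$
Both $\|A^{-1}\|$ and $1/r$ are bounded by a power of $\tau$. So for large $k$, (N) gives a nonsingular zero $s'\in B(s,r)$ of $G_k$. The nonsingular zeros of $G_k$ in $U^e$ form a finite set that is $\mathcal S$-definable over $P\langle b\rangle$. Hence $s'$ lies in $P\langle b\rangle$, and $z'=\zeta(s')$ proves the claim.

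If $t\in O$, the claim for $z=\tau$ contradicts $P\langle b\rangle\subseteq O$. So $t\notin O$, and therefore $t>M\langle b\rangle$. By (1), the element $z'$ in the claim has the form $ct^\lambda u$, with $c\in M\langle b\rangle^\times$, $\lambda\in K$ and $u\approx1$. Since $|c|^j<t$ for every integer $j$, (3) follows. ∎

### Every definable set is existential

We now work over $\mathbb R$. A *basic set* is a set $Z=X\cap(\mathbb R^m\times\Gamma)$, for some choice of $\ell_1,\dots,\ell_n$ and some $\mathcal S$-definable $X\subseteq\mathbb R^m\times D$. Its projection $\pi(Z)\subseteq\mathbb R^m$ is called *existential*. We regard $\Phi$ as a function on $\mathbb R^m\times D$, where (2) remains valid.

Existential sets are closed under finite unions, finite intersections, products, projections and linear isomorphisms. They include the $\mathcal S$-definable sets and the graphs of the functions $\ell|_{[1,2]}$, $\ell\in\mathcal L$.

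**Lemma 4.4.** *The closure of a basic set is basic. Since $D$ is compact, the closure of an existential set is therefore existential.*

*Proof.* By cell decomposition and induction on dimension, we may assume that $X=\psi(\mathbb R^e)$ is a $C^1$ cell on which $\Phi$ has constant rank $\rho$, and on which $\Phi_I$ is a submersion for a fixed set $I$ of $\rho$ rows. Then $\Phi$ takes finitely many values on $X\cap\Phi_I^{-1}(0)$. So there is $\eta>0$ such that
$$q\in X,\quad\Phi_I(q)=0,\quad|\Phi(q)|<\eta\quad\Longrightarrow\quad q\in Z.\tag{4}$$

There is also an $\mathcal S$-definable $\delta:X\to(0,\infty)$ such that, for $p\in X$ and $0<r\le1$,
$$|\Phi(p)|\le r\delta(p)\quad\Longrightarrow\quad\exists q\in X:\ \Phi_I(q)=0,\ |q-p|\le r.\tag{5}$$
If $\rho=0$, take $\delta=1$. Otherwise, at $\psi^{-1}(p)$ choose $\mathcal S$-definably:

- an invertible $\rho\times\rho$ submatrix $A$ of $d(\Phi_I\circ\psi)$;
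- a radius $r_0$ on which the Jacobian hypothesis of (N) holds in the corresponding variables;
- a bound $C\ge1$ for $\|d\psi\|$ on that ball.

By (N), the function $\delta(p)=\min(r_0,1/C)/(2\|A^{-1}\|)$ satisfies (5).

For $N\in\mathbb N$, let $Y_N$ be the set of $a\in\mathbb R^m\times D$ such that, for all sufficiently large $\xi$, some $p\in X$ satisfies
$$|p-a|\le\xi^{-1},\qquad\delta(p)\ge\xi^{-N},\qquad|T_a^{N+2}(p)|\le\xi^{-N-2}.\tag{6}$$
Each $Y_N$ is $\mathcal S$-definable.

Suppose that $a\in Y_N$ and $\Phi(a)=0$. For large $\xi$, (2) and (6) give $|\Phi(p)|\le\delta(p)/\xi$. By (5) there is $q\in X$ with $\Phi_I(q)=0$ and $|q-a|\le2/\xi$. By (4), $q\in Z$ for large $\xi$. Hence $a\in\operatorname{cl}Z$.

Conversely, let $a$ be a point of $\operatorname{cl}Z$ with coordinates in $M$. Then $\Phi(a)=0$. Proposition 4.3, applied to $X\cap B(a,1/t)$, gives a point $p$ of $Z$ in $U$ with $|p-a|\le1/t$ and $\delta(p)\ge t^{-N}$ for some $N$. By (2), condition (6) holds for $\xi=t$. Since $t>M$, o-minimality gives $a\in Y_N$.

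By saturation of $M$, finitely many $Y_N$ cover $\operatorname{cl}Z$. If $Y$ is their union, then $\operatorname{cl}Z=Y\cap(\mathbb R^m\times\Gamma)$. ∎

**Lemma 4.5.** *The boundary of an existential set $A=\pi(Z)\subseteq\mathbb R^m$ is contained in an existential set of dimension less than $m$.*

*Proof.* We first reduce to the case where $\pi|_Z$ has finite fibres. Let $a$ be a point of $A$ in $U$. Lemma 4.1, applied to the fibre $X_a$ over $\langle a\rangle_{\mathcal S}$, gives a map $\psi_a$ belonging to an $\mathcal S$-definable family $(\psi_c)$.

Let $X'$ be the set of all $(c,\psi_c(\sigma))$ such that $\psi_c$ is a $C^1$ map into $X_c$ and $\Phi\circ\psi_c$ is an immersion. Then $X'\subseteq X$ is $\mathcal S$-definable. The basic set $Z'=X'\cap Z$ has finite fibres, and $a\in\pi(Z')$. By saturation, finitely many such sets $\pi(Z')$ cover $A$.

Partition each $X'$ into $\mathcal S$-definable $C^1$ cells on which $\Phi$ and $(\Phi,\pi)$ have constant rank. The boundary of a finite union lies in the union of the boundaries. So we may assume that $Z$ is a manifold on which $\pi$ has constant rank and finite fibres. Then $\pi|_Z$ is an immersion.

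If $\dim Z<m$, the set $\operatorname{cl}A$ works. If $\dim Z=m$, then $A$ is open, and its boundary lies in $\pi(\operatorname{cl}Z\setminus Z)$. The set $\operatorname{cl}Z\setminus Z=\operatorname{cl}Z\setminus X$ is basic by Lemma 4.4, and it has dimension less than $m$. ∎

**Proposition 4.6.** *Every $\mathcal S'$-definable set is existential.*

*Proof.* It suffices to prove closure under complements. We use induction on the ambient dimension, the case of dimension $0$ being trivial.

Let $A\subseteq\mathbb R^{m+1}$ be existential. By Lemma 4.5, its boundary lies in an existential set $Y$ of dimension at most $m$. By the good directions lemma [D2, Ch. 7, §4], after a linear change of coordinates all fibres $Y_x$, $x\in\mathbb R^m$, are finite. Their sizes are uniformly bounded.

The sets $\{x:|Y_x|\ge k\}$ are existential. By induction, so are the sets $E_k=\{x:|Y_x|=k\}$. Partition $\mathbb R^{m+1}$ into finitely many sets $V$, each consisting of the $(x,y)$ such that $x\in E_k$ and $y$ is the $j$-th point of $Y_x$, or such that $x\in E_k$ and $y$ lies in the $j$-th interval of $\mathbb R\setminus Y_x$. Each $V$ is existential, as one sees by quantifying over the $k$ points of $Y_x$.

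Each fibre $V_x$ is contained in $A_x$ or disjoint from it. Writing $\mathrm{pr}$ for the projection to $\mathbb R^m$, we get
$$V\setminus A=V\cap\big((\mathbb R^m\setminus\mathrm{pr}(V\cap A))\times\mathbb R\big),$$
which is existential by induction. ∎

*Proof of Theorem B.* Let $f:\mathbb R\to\mathbb R$ be $\mathcal S'$-definable. By Proposition 4.6, its graph is the projection of a basic set $X\cap(\mathbb R^2\times\Gamma)$. Apply Proposition 4.3 to the fibre of $X$ over $t$. The resulting point has $f(t)$ as a coordinate. So either $f(t)=0$, or $z=f(t)$ satisfies (3) for some $\lambda\in K$.

Since $t>\mathbb R$, it follows that $f$ is polynomially bounded at $+\infty$. If $f(x)=x^r$ for $x>0$, then (3) forces $r=\lambda\in K$. ∎

## 5. Proof of Corollary C

**(1)** We have $\mathcal S^\Lambda\le(\mathcal S^{\rm re})^\Lambda$. By Theorem B and (F6), the larger structure is polynomially bounded with field of exponents $k(\mathcal S)(\Lambda)$. The smaller one already defines all these powers.

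**(2)** By (1) and Theorem B, $(\mathcal S^{\rm re})^{\mathbb R}$ is polynomially bounded. Let $\mathcal R$ be polynomially bounded with $\mathcal S\le\mathcal R\le(\mathcal S,\exp)$. By Theorem B, $\mathcal R^{\rm re}$ is polynomially bounded with field of exponents $k(\mathcal R)$. It lies between $\mathcal S^{\rm re}$ and $(\mathcal S^{\rm re},\exp)$, so Theorem A gives
$$\mathcal R\le\mathcal R^{\rm re}=(\mathcal S^{\rm re})^{k(\mathcal R)}\le(\mathcal S^{\rm re})^{\mathbb R}.$$

**(3)** Let $X$ be such a set, and put $\mathcal S_0=(\mathbb R,+,\cdot,\exp|_{[0,1]})$. The structure $(\mathcal S_0,X)$ is a reduct of $\mathbb R_{\rm an}$, so it is polynomially bounded with field of exponents $\mathbb Q$. It is also a reduct of $(\mathcal S_0,\exp)$. By Theorem A, it equals $\mathcal S_0^{\mathbb Q}=\mathcal S_0$. ∎
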